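\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\on}{\overline{\mathfrak{n}}}
\newcommand{\ou}{\overline{\mathfrak{u}}}
\newcommand{\bo}{\mathfrak{b}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\DS}{DS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
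\title{Kostant cohomology and the Duflo--Serganova functor\\ for simple highest weight modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Duflo--Serganova functor sends every simple highest weight module of a basic classical Lie superalgebra to a completely reducible module, in which a simple module and its parity shift never both occur. The highest weight and the odd element of square zero are arbitrary. For finite dimensional modules this was known through separate computations in each type. Our proof recovers the Kostant cohomology of the reduced module from that of the original module, far along an isotropic root. It rests on a parity property of Kostant cohomology, which we derive from the Hodge theory of hyperplane arrangements.
\end{abstract}

\section{Introduction and overview of main results}
\label{intro}

The terms of a Bernstein--Gelfand--Gelfand resolution are determined by Kostant cohomology \cite{BGG,Ko}. For Lie superalgebras such resolutions need not exist. Cheng, Kwon and Lam \cite{CKL} constructed them for tensor modules of $\mathfrak{gl}(m|n)$. Coulembier \cite{Co} obtained them for many more parabolic subalgebras, using a harmonic theory that is available for unitarizable modules. Unlike the classical resolutions, these are in general infinite, because the cohomology continues indefinitely along isotropic roots. We show that these infinite tails compute the Duflo--Serganova functor, whether or not a resolution exists. This allows us to determine that functor on all simple highest weight modules.

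Let $x$ be an odd element of a Lie superalgebra $\g$ with $[x,x]=0$. For a $\g$-module $M$, the space $\DS_xM=\ker x/\operatorname{im}x$ is a module over the Lie superalgebra $\g_x=\DS_x\g$, see \cite{DS,GHSS}. The functor is not exact, so there is no formal reason for it to preserve complete reducibility. Heidersdorf and Weissauer \cite{HW} nevertheless proved, for finite dimensional simple $\mathfrak{gl}(m|n)$-modules $L$, that $\DS_xL$ is completely reducible and that no cancellation takes place in its supercharacter. Gorelik and Heidersdorf \cite{GH} did the same for $\mathfrak{osp}(m|2n)$, and Gorelik \cite{Go2} for the exceptional algebras. These proofs compute the composition factors explicitly. In category $\cO$, the functor has been studied on Verma modules \cite{CS,Hi}, on Grothendieck groups \cite{HPS} and on unitarizable modules \cite{Sc}. To our knowledge its value on a general simple module has not been determined, even for $\mathfrak{gl}(m|n)$.

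Throughout, $\g$ is one of $\mathfrak{gl}(m|n)$, $\mathfrak{osp}(m|2n)$, $D(2,1;a)$, $G(3)$, $F(4)$ or a reductive Lie algebra, with a fixed non-degenerate invariant form. We write $\g=\on+\h+\n$, where $\bo=\h+\n$ is any Borel subalgebra. Its positive roots are $\Delta^+$, its Weyl vector is $\rho$, and $w\cdot\mu=w(\mu+\rho)-\rho$. The parity of an element $\gamma$ of the root lattice is $|\gamma|$. Morphisms are even, $\Pi$ is the parity shift and congruences are modulo $2$. We order $\C$ lexicographically, by real and then imaginary part, and put
\[
\ell(\mu)=\#\{\beta\in\Delta^+\mid(\mu+\rho,\beta)<0\},\qquad \mu\in\h^\ast .
\]
We denote by $M(\mu)$ and $L(\mu)$ the Verma module and the simple module whose highest weight vector has weight $\mu$ and parity $\ell(\mu)$. We call these modules \emph{normalized}. Every simple highest weight module is of the form $L(\mu)$ or $\Pi L(\mu)$.

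The group $\exp\n_{\overline0}$ acts on highest weight modules. Up to this group, $x$ is of the form
\begin{equation}
\label{normal}
x=x_1+\dots+x_r,\qquad 0\neq x_i\in\g_{\beta_i},
\end{equation}
where the $\beta_i$ are linearly independent, mutually orthogonal isotropic roots of either sign, see Lemma \ref{orbits}. Then $\g_x$ inherits a form and a Borel subalgebra from $\g$. Choose an integral linear function $\hgt$ on the root lattice which is positive on $\Delta^+$ and separates the $\beta_i$. Number these roots so that $\hgt\beta_1>\dots>\hgt\beta_r$. Our main result is the following.

\begin{theorem}
\label{main}
For every $\lambda\in\h^\ast$ and every $x$ as in \eqref{normal}, the $\g_x$-module $\DS_xL(\lambda)$ is a direct sum of normalized simple highest weight modules, and
\[
\DS_xL(\lambda)\cong\DS_{x_1}\DS_{x_2}\cdots\DS_{x_r}L(\lambda).
\]
Consequently, for every simple highest weight module $L$ and every odd $x$ with $[x,x]=0$, the module $\DS_xL$ is completely reducible and does not contain a simple module together with its parity shift.
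\end{theorem}

Since nothing cancels, the multiplicities at each step can be read off from supercharacters, see Corollary \ref{mult}. For finite dimensional $L$ we obtain a uniform proof of the complete reducibility theorems quoted above. We do not address whether the number of summands is always finite. The tool behind Theorem \ref{main} is the following form of Kostant's theorem.

\begin{theorem}
\label{parity}
We have $H_k(\on,L(\lambda))_\mu=0$ unless $k\equiv\ell(\lambda)+\ell(\mu)+|\lambda-\mu|$.
\end{theorem}

For $\mathfrak{gl}(m|n)$ and integer weights, a parity vanishing of this kind follows from the work of Brundan, Losev and Webster \cite{BLW}. We need it for all algebras, weights and Borel subalgebras, and with this particular function $\ell$, so we give a full proof.

Section \ref{classical} reviews the classical results behind our approach. Section \ref{roots} contains the combinatorics of isotropic roots. Theorem \ref{parity} is proved in Section \ref{Kostant}, and Theorem \ref{main} with its consequences in Section \ref{functor}. A computation on a toric variety is postponed to the Appendix.

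\section{Kostant's theorem, parity and intersection cohomology}
\label{classical}

For a semisimple Lie algebra and a dominant integral weight $\lambda$, Kostant \cite{Ko} showed that $H_k(\on,L(\lambda))$ has the weights $w\cdot\lambda$, with $w$ of length $k$. For infinite dimensional simple modules the weight determines only the parity of $k$. Vogan \cite{Vo} related this parity property to the Kazhdan--Lusztig conjecture and to the complete reducibility of certain modules attached to simple reflections. Cline, Parshall and Scott \cite{CPS} turned it into a criterion for a complex to split into simple modules, an idea which also underlies parity sheaves \cite{JMW}. Lemmas \ref{split} and \ref{twist}(iii) below are versions of these arguments.

In place of an invariant inner product we use geometry. Schechtman and Varchenko \cite{SV} realized the Chevalley complex of a contragredient Lie algebra by logarithmic forms on a hyperplane arrangement. Khoroshkin and Varchenko \cite{KV} proved that for small exponents these forms compute intersection cohomology. The resulting sheaves are the factorizable sheaves of \cite{BFS}. No flag variety is involved, and odd generators change only a character of a symmetric group. We extract the parity from these sheaves by a factorization modelled on Reineke's solution of the Harder--Narasimhan recursion \cite{Re} and on Dyer's formula for $R$-polynomials \cite{Dy}.

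\section{Isotropic roots and the length function}
\label{roots}

We use the standard facts on root systems and odd reflections in \cite{Mu}. In particular, $[\g_\gamma,\g_{\gamma'}]=\g_{\gamma+\gamma'}$ whenever $\gamma,\gamma'$ and $\gamma+\gamma'$ are roots.

\begin{lemma}
\label{planes}
Let $\alpha$ be an isotropic root. The roots in a plane spanned by $\alpha$ and a second root are
\begin{itemize}
\item[(a)] $\pm\alpha$ and multiples of one root orthogonal to $\alpha$, or
\item[(b)] $\pm\alpha,\pm\alpha',\pm(\alpha'-\alpha)$, with $\alpha'$ isotropic, as in $\mathfrak{sl}(2|1)$, or
\item[(c)] $\pm\delta\pm\epsilon,\pm\epsilon,\pm\delta,\pm2\delta$, with $\alpha=\delta-\epsilon$ and $\delta$ odd, as in $\mathfrak{osp}(3|2)$.
\end{itemize}
\end{lemma}
\begin{proof}
For some Borel subalgebra the plane is spanned by $\alpha$ and a second simple root. The connected diagrams of finite type with two nodes, one of them isotropic, are those of $\mathfrak{sl}(2|1)$ and $\mathfrak{osp}(3|2)$.
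\end{proof}

Let $h_\alpha\in\h$ correspond to $\alpha$ under the form. In cases (b) and (c) only the roots $\pm\alpha$ are orthogonal to $\alpha$. So $\ker\alpha\subset\h$ and the spaces $\g_\gamma$ with $\gamma\perp\alpha$, $\gamma\neq\pm\alpha$, span a subalgebra which commutes with $\g_{\pm\alpha}$. Its quotient by $\C h_\alpha$ is denoted by $\g[\alpha]=\on[\alpha]+\h[\alpha]+\n[\alpha]$, and the corresponding function $\ell$ by $\ell_\alpha$. This algebra is again in our list. It is $\g_x$ for $0\ne x\in\g_{\pm\alpha}$, and iterating the construction gives $\g_x$ for $x$ as in \eqref{normal}, see \cite{DS}. A weight $\mu\perp\alpha$ restricts to a weight $\mu|$ of $\h[\alpha]$.

\begin{lemma}
\label{length}
Let $\beta$ be a simple root.
\begin{itemize}
\item[(i)] If $\beta$ is isotropic, the positive roots not orthogonal to $\beta$ are partitioned into pairs $\{\gamma,\gamma+\beta\}$. For $\mu\perp\beta$ we have $\ell(\mu)\equiv\ell_\beta(\mu|)$, and hence $\ell(\mu-\beta)\equiv\ell(\mu)$.
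\item[(ii)] The odd reflection at an isotropic $\beta$ does not change the set of normalized simple modules. If $(\mu,\beta)\neq0$, then $M(\mu)$ is the normalized Verma module of weight $\mu-\beta$ for the new Borel subalgebra.
\item[(iii)] If $\beta$ is not isotropic, then $\ell(s_\beta\cdot\mu)\equiv\ell(\mu)+1+|\beta|$, unless $\beta$ is even and $s_\beta\cdot\mu=\mu$.
\end{itemize}
\end{lemma}
\begin{proof}
The pairs in (i) are visible in Lemma \ref{planes}. Each consists of an even and an odd root, so $\rho|$ is the Weyl vector of $\g[\beta]$. Since $(\mu+\rho,\beta)=0$, each pair contributes $0$ or $2$ to $\ell(\mu)$.

For (ii), suppose first that $\mu\perp\beta$. The highest weight vector of $L(\mu)$ does not change, and (i) applies to both Borel subalgebras. Otherwise the highest weight vector changes parity, $\mu+\rho$ is unchanged, and replacing $\beta$ by $-\beta$ changes $\ell$ by one.

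Part (iii) holds because $s_\beta$ permutes the positive roots other than $\beta$ and $2\beta$.
\end{proof}

Let $\beta\in\Delta^+$ be non-isotropic with $\beta/2$ not a root. We call $\mu$ \emph{$\beta$-integral} if $2(\mu+\rho,\beta)/(\beta,\beta)$ is an integer, which is odd if $\beta$ is odd. This depends only on $\mu$ modulo the root lattice. If this integer is moreover positive (negative), we call $\mu$ \emph{$\beta$-dominant} (\emph{$\beta$-antidominant}). Define a matrix $J$ by
\[
J_{\lambda\mu}=\begin{cases}1&\text{if $\mu=s_\beta\cdot\lambda$ and $\lambda$ is $\beta$-dominant},\\
(-1)^{j-1}&\text{if $\mu=\lambda-j\beta$ with $j\geq1$, $\beta\in\Delta^+$ isotropic and $(\lambda+\rho,\beta)=0$},\\
0&\text{otherwise.}\end{cases}
\]
The Jantzen sum formula (\cite{Go1}, \cite[Theorem 10.3.1]{Mu}) states that $M(\lambda)$ has submodules $M^1\supset M^2\supset\cdots$, with $M^1$ the maximal one, such that
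\begin{equation}
\label{sum}
\sum_{i>0}\ch M^i=\sum_\mu J_{\lambda\mu}\ch M(\mu).
\end{equation}

\begin{lemma}
\label{congruence}
If $J_{\lambda\mu}\neq0$, then $(J^2)_{\lambda\mu}+1\equiv\ell(\lambda)+\ell(\mu)+|\lambda-\mu|$.
\end{lemma}
\begin{proof}
Write $\lambda-\mu=j\alpha$ with $\alpha$ an indivisible positive root. Suppose that $\alpha$ is simple. If it is not isotropic, both sides are odd by Lemma \ref{length}(iii). If it is isotropic, both are congruent to $j$ by Lemma \ref{length}(i).

In general, $\alpha$ can be made simple by successively reflecting the positive system at simple roots $\beta\neq\alpha$. We index the matrices by $\rho$-shifted weights in one coset of the root lattice, and keep $u=\lambda+\rho$ and $v=\mu+\rho$ fixed. It suffices to show that one such step changes both sides equally.

Let $J_0$ be the part of $J$ belonging to directions other than $\beta$. Modulo $2$, the step adds $R+\Theta$ to $J$, where $R$ and $\Theta$ are as follows. For non-isotropic $\beta$, $R$ is the permutation matrix of $s_\beta$ if the coset is $\beta$-integral, and zero otherwise. For isotropic $\beta$, $R_{ww'}=1$ if $w\perp\beta$ and $w-w'\in\Z\beta$, and $R_{ww'}=0$ otherwise. The matrix $\Theta$ is diagonal. It is the indicator of $\beta^\perp$ if $\beta$ is even or isotropic, and zero otherwise. The right-hand side of the congruence changes by $\Theta_{uu}+\Theta_{vv}$. The left-hand side changes by the same amount plus $(J_0R+RJ_0)_{uv}$. We claim that the last number is even.

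For non-isotropic $\beta$ this holds because $s_\beta$ preserves $J_0$. Let $\beta$ be isotropic, and regard the non-zero entries of $J_0$ as oriented edges. If $v\perp\beta$, then $(J_0R)_{uv}$ counts modulo $2$ the edges from $u$ to the string $v+\Z\beta$, and otherwise it is zero. The other term is described symmetrically. All edges involved are parallel to the plane of $\alpha$ and $\beta$, to which we apply Lemma \ref{planes} with $\beta$ as the isotropic root. In case (a) the two counts are equal.

In cases (b) and (c) the plane is non-degenerate and we project orthogonally onto it. Let $\pm\beta'$ be its other isotropic roots. Each reflection interchanges the lines $\C\beta=\beta^\perp$ and $\C\beta'$. So a point outside $\C\beta$ is joined to $\C\beta$ only if it equals $t\beta'$ with $t\neq0$. In case (b) there are two such edges if $t\in\Z$ and none otherwise. In case (c) the edges in the directions $\epsilon$, $\delta$, $\beta'$ exist if $2t\in\Z$, $2t\in2\Z+1$, $t\in\Z$, respectively. Thus there are always zero or two edges, and they end on the same string. They have the same orientation, because $\beta$ is simple and so the sign of any other root is determined modulo $\beta$. Both counts are therefore even.
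\end{proof}

\begin{lemma}
\label{orbits}
Every odd $x$ with $[x,x]=0$ is conjugate under $\exp\n_{\overline0}$ to an element of the form \eqref{normal}.
\end{lemma}
\begin{proof}
Consider $\mathfrak{gl}(V)$ (compare \cite{CS}) or $\mathfrak{osp}(V)$. By the Bruhat decomposition we may assume that $\operatorname{im}x\subset\ker x\subset V$ are spanned by weight vectors. In the first case $x$ is an odd isomorphism $V/\ker x\to\operatorname{im}x$. In the second, $\operatorname{im}x$ is isotropic and $x$ is a tensor of full rank in $(\operatorname{im}x)_{\overline0}\otimes(\operatorname{im}x)_{\overline1}$. The stabilizer of the subspaces induces independent, arbitrary unitriangular transformations on the homogeneous spaces involved. A second Bruhat decomposition makes $x$ monomial, as required. For the exceptional algebras a non-zero $x$ lies in the orbit of a highest weight vector of $\g_{\overline1}$ \cite{DS}, and one Bruhat decomposition suffices.
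\end{proof}

\section{Kostant cohomology}
\label{Kostant}

We collect the homology groups in the unitriangular matrix
\[
P_{\lambda\mu}=\sum_k(-q)^k\dim H_k(\on,L(\lambda))_\mu .
\]
Its off-diagonal entries lie in $q\Z[q]$, and $\ch L(\lambda)=\sum_\mu P_{\lambda\mu}(1)\ch M(\mu)$. A bar over a matrix denotes the substitution $q\mapsto q^{-1}$, and $z=q-q^{-1}$.

Fix $\mu\leq\lambda$ and write $\lambda-\mu=\sum_{i\in I}\alpha_i$ as a sum of $N$ simple roots, with repetitions. Let $\Sigma$ be the group of permutations of $I$ which preserve $i\mapsto\alpha_i$. Let $\chi$ be the sign of its action on the indices with $\alpha_i$ even. A superscript $\chi$ denotes the isotypic component. The function
\[
\Phi_{\lambda\mu}=\prod_it_i^{-\hbar(\lambda,\alpha_i)}\prod_{i<j}(t_i-t_j)^{\hbar(\alpha_i,\alpha_j)}
\]
has a $\Sigma$-invariant logarithmic derivative, so it defines an equivariant local system of rank one. Let $\cI_{\lambda\mu}$ be its intersection complex on $\C^I$, normalized to be perverse. Let $\cF_{\lambda\mu}$ be the restriction to $\T=(\C^\ast)^I$. The function $\Phi_{\lambda\mu}$ has degree zero precisely if $(\lambda+\rho,\lambda+\rho)=(\mu+\rho,\mu+\rho)$. In that case we call $\lambda$ and $\mu$ \emph{resonant}. Each argument below involves finitely many pairs of weights, and $\hbar\neq0$ is taken sufficiently small for all of them.

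\begin{proposition}
\label{dictionary}
We have $\dim H^{-k}(\C^I,\cI_{\lambda\mu})^\chi=\dim H_k(\on,L(\lambda))_\mu$.
\end{proposition}
\begin{proof}
Let $\g_I$ be the contragredient Lie algebra with even generators $e_i,f_i$, $i\in I$, and symmetric matrix $(\alpha_i,\alpha_j)$. Let $L_I$ be its simple module with highest weight given by the numbers $(\lambda,\alpha_i)$. Let $C_I$ be the part of the Chevalley complex $\Lambda\on_I\otimes L_I$ which has degree one in each $f_i$. By \cite[Theorem 6.6]{SV}, $C_I\otimes\mathrm{sgn}$ is the complex of flag forms of the weighted arrangement of $\Phi_{\lambda\mu}$, with $\Lambda^k$ in degree $N-k$. This is the image of the Shapovalov map from the flag complex to the Aomoto complex. By \cite[Sections 5 and 6]{KV}, for a central arrangement with small exponents the complex of flag forms computes the intersection cohomology, compatibly with finite symmetry groups.

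It remains to identify $(\Lambda\on\otimes L(\lambda))_\mu$ with $(C_I\otimes\mathrm{sgn})^\chi$. Take supercommuting variables $\theta_i$ of parity $|\alpha_i|$. Substitute $\sum_{\alpha_i=\alpha}\theta_if_i$ for each generator $f_\alpha$ and take the coefficient of $\prod_i\theta_i$. This polarization gives the required isomorphism for the free Lie (super)algebras and their Verma modules. One obtains $\on$ and $L(\lambda)$ from these by dividing out the elements killed by all words in the $e_\alpha$ which lead to a negative simple root, respectively to the highest weight. The same holds for $\on_I$ and $L_I$. Up to sign, $e_i$ applied to the polarization of $y$ is the polarization of $e_{\alpha_i}y$ on $I\setminus\{i\}$. Hence the two kernels correspond.
\end{proof}

Until the last step of this section, we assume that $\hbar$ and all $(\alpha,\beta)$ and $(\lambda,\alpha)$, for roots $\alpha,\beta$, are rational. The local system then has finite monodromy. So $\cI_{\lambda\mu}$ is a summand of the complexification of a pure Hodge module of weight $N$, and we can use the formalism of weights in \cite{Sa}. For the cohomology groups derived from it we put
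\[
[H^\bullet]=\sum_{k,w}(-1)^kq^{N-w}\dim(\operatorname{gr}^W_wH^k)^\chi,\qquad E_{\lambda\mu}=[H_c^\bullet(\T,\cF_{\lambda\mu})].
\]
This class is additive in long exact sequences and multiplicative for external products. For $N=1$, the constant perverse sheaf on $\C^\ast$ has $[H_c^\bullet]=z$ and $[H^\bullet]=-z$. If $\lambda$ and $\mu$ are not resonant, the monodromy along the scaling action is non-trivial and $E_{\lambda\mu}=0$.

\begin{lemma}
\label{bar}
We have $\overline P=PE$, and hence $E\overline E=1$. Moreover,
\begin{equation}
\label{bound}
\dim H_c^\bullet(\T,\cF_{\lambda\mu})^\chi\leq\sum_\kappa[M(\lambda):L(\kappa)]\,\dim H_\bullet(\on,L(\kappa))_\mu ,
\end{equation}
where composition factors are counted regardless of parity.
\end{lemma}
\begin{proof}
Since $\cI_{\lambda\mu}$ is conic, $H^k(\C^I,\cI_{\lambda\mu})$ equals the stalk cohomology at the origin. The former has weights $\geq N+k$ and the latter has weights $\leq N+k$. So both are pure, and have class $P_{\lambda\mu}$. By duality and Proposition \ref{dictionary} for $-\hbar$, the class of $H_c^\bullet(\C^I,\cI_{\lambda\mu})$ is $\overline P_{\lambda\mu}$.

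Consider the stratum on which exactly the coordinates in $I'\subset I$ vanish, and put $\kappa=\lambda-\sum_{i\in I'}\alpha_i$. Up to a constant,
\begin{equation}
\label{factor}
\Phi_{\lambda\mu}=\Phi_{\lambda\kappa}(t_{I'})\,\Phi_{\kappa\mu}(t_{I\setminus I'})\prod_{i\in I',\,j\notin I'}(1-t_i/t_j)^{\hbar(\alpha_i,\alpha_j)}.
\end{equation}
The last factor has an invariant branch, equal to $1$ on the stratum, in an \'etale neighbourhood. So $\cI_{\lambda\mu}$ restricts to the product of $\cF_{\kappa\mu}$ with the stalk of $\cI_{\lambda\kappa}$ at the origin. The subsets $I'$ with given $\kappa$ form one $\Sigma$-orbit. By Frobenius reciprocity they contribute $P_{\lambda\kappa}E_{\kappa\mu}$, which proves $\overline P=PE$.

Now push all sheaves forward to $\C^I/\Sigma$ and take $\chi$-components. The sheaves of the pair $(\kappa,\mu)$ are placed there by adding zero coordinates. The $\cI_{\kappa\mu}$ become distinct simple perverse sheaves. By \eqref{factor}, the class of $\cI_{\kappa\mu}$ in the Grothendieck group is that of $\sum_{\kappa'}P_{\kappa\kappa'}(1)j_!\cF_{\kappa'\mu}$, where $j$ denotes the affine inclusion of the relevant torus. Inverting this relation shows that the perverse sheaf $j_!\cF_{\lambda\mu}$ has composition factors $\cI_{\kappa\mu}$, with multiplicities $[M(\lambda):L(\kappa)]$. This gives \eqref{bound}.
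\end{proof}

Attach to the simple roots real numbers which are linearly independent over $\Q$. For $\mu<\lambda$, let the \emph{slope} $\sigma(\lambda-\mu)$ be the average of these numbers over the $\alpha_i$, $i\in I$. Two slopes are equal precisely if the vectors are proportional. By recursion on $N$ there is a unique factorization
\[
E=\prod_\sigma W^\sigma ,
\]
with slopes increasing from left to right, where $W^\sigma$ is unitriangular and its off-diagonal entries are supported on pairs of slope $\sigma$. We write $W_{\lambda\mu}$ for the entry of $W^{\sigma(\lambda-\mu)}$. It vanishes unless $\lambda$ and $\mu$ are resonant.

Choose $\nu\in\h^\ast$ with all $(\nu,\alpha)$ integers, such that $(\nu,\lambda-\kappa)$ has the sign of $\sigma(\lambda-\kappa)-\sigma(\lambda-\mu)$ whenever $\mu\leq\kappa<\lambda$. This is possible because these conditions define a non-empty open cone in a rational hyperplane. For a general $c\in\Q$ put
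\begin{equation}
\label{generic}
\lambda'=\lambda+c\nu,\qquad\mu'=\mu+c\nu .
\end{equation}
Then $J_{\lambda'\mu'}=J_{\lambda\mu}$, and every weight between $\mu'$ and $\lambda'$ which is resonant with $\lambda'$ lies on the segment joining them.

\begin{lemma}
\label{monomial}
Let $\mu<\lambda$. If $J_{\lambda\mu}=0$, then $W_{\lambda\mu}=0$. Otherwise $W_{\lambda\mu}=\pm zq^k$ with $k\equiv(J^2)_{\lambda\mu}$.
\end{lemma}
\begin{proof}
We may assume resonance. By Proposition \ref{toric} in the Appendix, $W_{\lambda\mu}=z[V]$, where $V$ has half the dimension of $H_c^\bullet(\T,\cF_{\lambda'\mu'})^\chi$. We compute the latter from \eqref{sum}. Only weights $\geq\mu'$ matter, and by the Casimir operator all composition factors in this range have their highest weight on the segment.

If $J_{\lambda\mu}=0$, then $M(\lambda')$ agrees with $L(\lambda')$ in this range, and \eqref{bound} gives $V=0$. If $J_{\lambda\mu}\neq0$ and the direction is not isotropic, the maximal submodule is a line of weight $\mu'$ in this range. The right-hand side of \eqref{bound} is then $2$, and $E_{\lambda'\mu'}=z$. Finally, let $\lambda-\mu=j\alpha$ with $\alpha$ an isotropic root. Induction on $\kappa-\mu'$ in \eqref{sum} shows that the maximal submodule of $M(\kappa)$ agrees with $L(\kappa-\alpha)$ in this range, up to parity, for all $\kappa$ on the segment. So $P_{\kappa,\kappa-i\alpha}=(-q)^i$ on the segment. The right-hand side of \eqref{bound} is again $2$, and $E_{\lambda'\mu'}=z(-q)^{1-j}$. In the last two cases we conclude that $\dim V=1$.

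Thus $W_{\lambda\mu}=zw_{\lambda\mu}q^{k_{\lambda\mu}}$, with $w_{\lambda\mu}=\pm J_{\lambda\mu}$. Put $q=e^h$, so that $W_{\lambda\mu}=2hw_{\lambda\mu}(1+hk_{\lambda\mu})+O(h^3)$. The coefficient of $h^2$ in $E\overline E=1$ gives
\[
k_{\lambda\mu}w_{\lambda\mu}=\sum_{\mu<\kappa<\lambda}\pm w_{\lambda\kappa}w_{\kappa\mu},
\]
with the minus sign when $\sigma(\lambda-\kappa)<\sigma(\kappa-\mu)$. Reduction modulo $2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parity}]
We first keep the rationality assumption. By Lemmas \ref{congruence} and \ref{monomial}, all exponents of $q$ in $W_{\lambda\mu}$ are congruent to $\ell(\lambda)+\ell(\mu)+|\lambda-\mu|$. This property is preserved by matrix products, so it holds for $E$. For $\mu<\lambda$ we have
\[
\overline P_{\lambda\mu}-P_{\lambda\mu}=\sum_{\kappa>\mu}P_{\lambda\kappa}E_{\kappa\mu},\qquad P_{\lambda\mu}\in q\Z[q].
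\]
By induction the property holds for $P$, which is the assertion. Note that $\ell$ was used only through the congruence in Lemma \ref{congruence}, on the interval between $\mu$ and $\lambda$.

In general, let $p$ be the vector of parameters $(\alpha,\beta)$ and $(\lambda,\alpha)$, with $\alpha,\beta$ simple. Let $Z$ be the smallest subspace defined over $\Q$ which contains $p$. Choose rational coordinates $y_j$ on $Z$ in which all parameters are integral linear forms. The numbers $y_j(p)$ are linearly independent over $\Q$. Let $p'\in Z$ have algebraically independent coordinates. For all but countably many $\hbar$, each of the families $\exp(\pi i\hbar y_j(p))$ and $\exp(\pi i\hbar y_j(p'))$ is algebraically independent. An automorphism of $\C$ then carries one equivariant local system to the other. By Proposition \ref{dictionary}, $P_{\lambda\mu}$ is the same at $p$ and $p'$.

The coefficients of $P_{\lambda\mu}$ are determined by ranks of matrices whose entries are polynomials over $\Q$ in the parameters. So $P_{\lambda\mu}$ keeps its value at a general rational point $p''\in Z$. This point defines $\g$ with a rescaled form, or another member of the family $D(2,1;a)$. It has the same matrix $J$ on the interval, since $J$ is given by the vanishing of finitely many rational linear forms. The first paragraph applies to $p''$, with the function $\ell$ transported from $p$.
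\end{proof}

\section{The Duflo--Serganova functor}
\label{functor}

It is essential to keep the complex defined by $x$, rather than only its cohomology. A \emph{differential module} $K$ is a weight module with an odd operator of square zero which supercommutes with $\g$. Its cohomology is denoted by $H(K)$. A bounded complex of modules defines one by $\bigoplus_k\Pi^kM^k$. We work in the derived category of differential modules, whose shift functor is $\Pi$.

We write $H_\bullet(\on,K)$ and $H^\bullet(\n,K)$ for the cohomology of the total complexes $S(\Pi\on)\otimes K$ and $\Hom(S(\Pi\n),K)$. So the homological degree is now included in the parity. Let $K^\vee$ be the dual of $K$, taken weight by weight and twisted by the Chevalley automorphism. We have $L(\mu)^\vee\cong L(\mu)$, and we use three standard facts.
\begin{itemize}
\item $\Hom(M(\mu),K)$ is the part of $H^\bullet(\n,K)_\mu$ of parity $\ell(\mu)$.
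\item $H^\bullet(\n,K^\vee)_\mu$ is the dual of $H_\bullet(\on,K)_\mu$.
\item If $H(K)$ has no weights greater than $\mu$, then $H^\bullet(\n,K)_\mu=H(K)_\mu=H_\bullet(\on,K)_\mu$.
\end{itemize}
The first follows from the Chevalley resolution of $M(\mu)$, the second from the definitions and the third from the filtration by symmetric degree.

\begin{definition}
We call $K$ \emph{left even} at $\mu$ if $H_\bullet(\on,K)_\mu$ is purely of parity $\ell(\mu)$, and \emph{right even} at $\mu$ if this holds for $H^\bullet(\n,K)_\mu$. Without a specified weight, the condition is meant for all $\mu$. We call $K$ \emph{bounded} if there is a real linear height function on $\h^\ast$, positive on $\Delta^+$, for which the part of $H(K)$ above any given height is finite dimensional. We call $K$ \emph{even} if it is bounded, left even and right even.
\end{definition}

Theorem \ref{parity} says that every $L(\lambda)$ is even.

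\begin{lemma}
\label{split}
\begin{itemize}
\item[(i)] If $A$ is even, then $H(A)$ is a direct sum of normalized simple modules, and $H_\bullet(\on,A)\cong H_\bullet(\on,H(A))$.
\item[(ii)] If the cone of a morphism $\phi:A\to B$ between even objects is left even, then it is right even.
\end{itemize}
\end{lemma}
\begin{proof}
We first show that $\Hom(L(\mu),K)\to\Hom(M(\mu),K)$ is surjective if $K$ is right even. Put $N_0=L(\mu)$. Suppose that $N_i$ is left even and non-zero, and choose a weight $\mu_i$ of $H(N_i)$ of maximal height. A non-zero vector of this weight has parity $\ell(\mu_i)$. It defines a morphism $M(\mu_i)\to N_i$ which is injective on $H_\bullet(\on,-)$. The cone $N_{i+1}$ is therefore left even. Each step removes one dimension of cohomology at the maximal height, so the homotopy colimit of the $N_i$ is zero. Since $\Hom(\Pi M(\mu_i),K)=0$, every morphism $\Pi N_1\to K$ extends successively to all $\Pi N_i$. It factors through the homotopy colimit and vanishes. The triangle $M(\mu)\to L(\mu)\to N_1$ now gives the surjectivity. Applied to $K^\vee$, this shows that if $K$ is left even, every linear form on $H_\bullet(\on,K)_\mu$ is induced by a morphism $K\to L(\mu)$.

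Let $\phi$ be as in (ii). By parity it is injective on $H_\bullet(\on,-)$. Choose a weight $\mu$ of $H(A)$ of maximal height. By the above, there is a morphism $L(\mu)\to A$ which is non-zero on the highest weight line, and then a morphism $B\to L(\mu)$ such that the composition with $\phi$ is non-zero on that line. This composition is an isomorphism. Hence $\phi$ is the direct sum of the identity of $L(\mu)$ and a morphism $A_1\to B_1$ with the same properties. We repeat this procedure. The maximal height of $H(A_i)$ tends to $-\infty$. So in any given weight, $H(A_i)$, $H_\bullet(\on,A_i)$ and $H^\bullet(\n,A_i)$ eventually vanish. It follows that $\phi$ is injective on $H^\bullet(\n,-)$, which proves (ii). Taking for $\phi$ the identity proves (i).
\end{proof}

Let $\alpha\in\Delta^+$ be isotropic and $0\neq x\in\g_{-\alpha}$. For a bounded complex $M$ in $\cO$, let $D_\alpha M$ be the subspace on which $h_\alpha$ vanishes, with $x$ added to the differential. This is a differential $\g[\alpha]$-module. Since $h_\alpha\in[x,\g]$, the other eigenspaces of $h_\alpha$ are acyclic. So $H(D_\alpha M)=\DS_xM$ if $M$ is a module. The functor $D_\alpha$ sends short exact sequences to triangles. It therefore preserves quasi-isomorphisms of bounded complexes.

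\begin{lemma}
\label{tail}
Let $\alpha$ be simple. Then $D_\alpha M$ is bounded. If $\mu\perp\alpha$ and all weights of $M$ are congruent to $\mu$ modulo the root lattice, there is an even isomorphism
\[
H_\bullet(\on[\alpha],D_\alpha M)_{\mu|}\cong H_\bullet(\on,M)_{\mu-j\alpha}\qquad\text{for }j\gg0.
\]
\end{lemma}
\begin{proof}
Write $\on=\C x+\ou$, where the ideal $\ou$ is the sum of the other negative root spaces. Take a height function which vanishes on $\C\alpha$ and is positive on the other simple roots. As $M$ is finitely generated over $U(\ou)$, both $M$ and $C=S(\Pi\ou)\otimes M$ are finite dimensional above any height. This proves boundedness, and shows that $C'=\bigoplus_{k\in\Z}C_{\mu+k\alpha}$ is finite dimensional.

The Chevalley complex of $\on$ is $\C[\xi]\otimes C$, where $\xi=\Pi x$ is even and the differential is $d_C+x\partial_\xi$. In the basis $\xi^k/k!$, its part of weight $\mu-j\alpha$ is $(C',d_C+x)$ for $j\gg0$. By Lemma \ref{length}(i), the inclusion of $\on[\alpha]$ in $(\ou,\operatorname{ad}x)$ is a quasi-isomorphism. Filtering by symmetric degree, we may therefore replace $\ou$ by $\on[\alpha]$ in $C'$. The resulting complex computes the left-hand side.
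\end{proof}

Not every isotropic root can be made simple, even up to sign, by odd reflections. An example is $\delta+\epsilon$ in $\mathfrak{osp}(3|2)$. Since the Weyl group does not act on infinite dimensional modules, we reach such roots by twisting functors.

Let $\beta$ be a non-isotropic simple root, with Chevalley generators $e,f$. Put $F=f$ if $\beta$ is even and $F=f^2$ if $\beta$ is odd. Let $s$ denote both $s_\beta$ and its usual lift to an inner automorphism of $\g$. If $F$ acts injectively on $M\in\cO$, let $M_F$ be the Ore localization and let $TM$ be the twist of $M_F/M$ by $s$. We use two results from \cite[Section 5]{CM}, which for Lie algebras are in \cite{AS}. The module $TM$ belongs to $\cO$. If $L$ is simple, has $\beta$-integral weights and $F$ acts injectively on it, there is an exact sequence
\begin{equation}
\label{TL}
0\to U\to TL\to L\to0
\end{equation}
in which $F$ acts locally nilpotently on $U$. The surjection is even, because $s$ moves the weights by integer multiples of an even root.

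\begin{lemma}
\label{twist}
Let $M$ be a bounded complex in $\cO$ on whose terms $F$ acts injectively.
\begin{itemize}
\item[(i)] If $\mu$ is not $\beta$-antidominant, then $H_\bullet(\on,TM)_\mu\cong\Pi^{|\beta|}H_\bullet(\on,M)_{s\cdot\mu}$. If $\mu$ is not $\beta$-dominant, then $H^\bullet(\n,TM)_\mu\cong\Pi^{|\beta|}H^\bullet(\n,M)_{s\cdot\mu}$.
\item[(ii)] Let $\alpha\in\Delta^+$ be isotropic with $\alpha-\beta$ a root. Then $s$ identifies $\g[\alpha]$ with $\g[s\alpha]$, including their forms and Borel subalgebras, and $D_\alpha M\cong D_{s\alpha}(\Pi TM)$.
\item[(iii)] If $M$ is a normalized simple module, there is an exact sequence $0\to B\to\Pi TM\to\Pi A\to0$ in which $A$ and $B$ are finite direct sums of normalized simple modules.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\mathfrak u$ and $\ou$ be the sums of the positive and negative root spaces not proportional to $\beta$. Put $K(M)=S(\Pi\ou)\otimes M$. The enveloping algebra of $\on/\ou$ is $\C[f]$, so $H_\bullet(\on,M)_\mu$ is computed by $f:K(M)_{\mu+\beta}\to K(M)_\mu$, with the target in its own parity. The complexes $K(M)$ and $K(TM)$ are sums of modules in $\cO$ for the subalgebra generated by $\h,e,f$. On such a module $K$, the operator $ef$ is invertible on $K_{\mu+\beta}$ unless $\mu$ is $\beta$-antidominant, as one sees on Verma modules. For such $\mu$ the map $f$ into $K_\mu$ is injective, the map $e$ out of it is surjective, and
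\begin{equation}
\label{rankone}
(\ker e)_\mu\cong(K/fK)_\mu .
\end{equation}
Next, $f$ acts bijectively on $K(M_F)$. Hence it is surjective on $K(M_F)/K(M)$, and it maps the kernel isomorphically to $K(M)/fK(M)$. After twisting by $s$, this says that $e$ is surjective on $K(TM)$ and that
\begin{equation}
\label{snake}
(\ker e|_{K(TM)})_\mu\cong\Pi^{|\beta|}\big(K(M)/fK(M)\big)_{s\cdot\mu}.
\end{equation}
The first claim follows from \eqref{snake} and \eqref{rankone} for $K(TM)$. For the second, use $\Hom(S(\Pi\mathfrak u),M)$ as $K(M)$. Then $H^\bullet(\n,M)_\mu$ is computed by $e:K(M)_\mu\to K(M)_{\mu+\beta}$. Combine \eqref{snake} with \eqref{rankone} for $K(M)$ in weight $s\cdot\mu$.

(ii) By Lemma \ref{planes}, $\beta$ is not orthogonal to $\alpha$, so $s$ preserves the signs of the roots of $\g[\alpha]$. The same lemma shows that $F\in[x,\g]$. So $F$ is both invertible and null-homotopic on the total complex of $M_F$ with $x$, which is therefore acyclic. Now apply $D_\alpha$ to $0\to M\to M_F\to M_F/M\to0$.

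(iii) By (i) and Lemma \ref{length}(iii), $\Pi TM$ is even if its weights are not $\beta$-integral. In that case we take $A=0$ and use Lemma \ref{split}(i). In the integral case $\Pi TM$ is left even at $\beta$-dominant weights and right even at $\beta$-antidominant weights. The triangle $M\to\Pi U\to\Pi TM$ obtained from \eqref{TL} gives the same for $\Pi U$.

Both versions of $K(U)$ are direct sums of finite dimensional simple modules for $\mathfrak{sl}(2)$ or $\mathfrak{osp}(1|2)$. Consequently the homology and cohomology of $U$ vanish at weights with $s\cdot\mu=\mu$, and otherwise their values at $\mu$ and $s\cdot\mu$ differ by $\Pi^{1+|\beta|}$. By Lemma \ref{length}(iii), $\Pi U$ is even. Lemma \ref{split}(i) allows us to take $A=M$ and $B=\Pi U$.
\end{proof}

We say that $M$ is \emph{even along $\alpha$} if for every $\mu$ it is left even at $\mu-j\alpha$ for all sufficiently large $j$.

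\begin{proposition}
\label{rank1}
Let $\alpha\in\Delta^+$ be isotropic.
\begin{itemize}
\item[(i)] For every bounded complex $M$ in $\cO$, the object $D_\alpha M$ is bounded. It is left even if $M$ is even along $\alpha$.
\item[(ii)] For every normalized simple module $L$, the object $D_\alpha L$ is even.
\end{itemize}
\end{proposition}
\begin{proof}
We treat all Borel subalgebras at once, by induction on the number of $\gamma\in\Delta^+$ with $\alpha-\gamma\in\Delta^+$.

If there are none, $\alpha$ is simple. Part (i) follows from Lemmas \ref{tail} and \ref{length}(i). With Theorem \ref{parity} it shows that $D_\alpha L$ is left even. The dual $(D_\alpha L)^\vee$ is $D_{-\alpha}L$, formed for the Borel subalgebra obtained by the odd reflection at $\alpha$. This Borel subalgebra induces the same one on $\g[\alpha]$, and $L$ remains normalized by Lemma \ref{length}(ii). So the dual is left even as well. Its weight spaces are finite dimensional, and hence $D_\alpha L$ is right even.

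Otherwise there is a simple root $\beta$ such that $\alpha-\beta\in\Delta^+$. By Lemma \ref{planes}, $(\alpha,\beta)\neq0$ and neither $\alpha+\beta$ nor $\alpha+2\beta$ is a root. So reflecting the positive system at $\beta$ decreases the induction parameter.

Suppose that $\beta$ is isotropic. The reflection changes neither $\cO$, nor $D_\alpha$, nor the Borel subalgebra of $\g[\alpha]$. We have $(\mu-j\alpha,\beta)\neq0$ for $j\gg0$. By Lemma \ref{length}(ii), the notions of a normalized simple module and of a complex even along $\alpha$ do not change either. So the induction hypothesis applies.

Suppose that $\beta$ is not isotropic. Then the proposition holds for $s\alpha$ and the given Borel subalgebra. For (i), replace $M$ by a truncated projective resolution. Its terms are submodules of modules with Verma flags, so $F$ acts injectively on them. Since $2(\alpha,\beta)/(\beta,\beta)$ is a positive integer, the weight $\mu-j\,s\alpha$ is neither $\beta$-antidominant nor fixed by the shifted action of $s$ for $j\gg0$. By Lemmas \ref{twist}(i) and \ref{length}(iii), $\Pi TM$ is even along $s\alpha$ if $M$ is even along $\alpha$. Now (i) follows from Lemma \ref{twist}(ii).

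For (ii), the operator $F$ is either locally nilpotent or injective on $L$. In the first case $s$ acts on $L$ and gives $D_\alpha L\cong D_{s\alpha}L$. In the second case Lemma \ref{twist}(ii) and (iii) give a triangle
\[
D_{s\alpha}A\to D_{s\alpha}B\to D_\alpha L .
\]
The first two terms are even by induction. The third is bounded and left even by (i) and Theorem \ref{parity}. By Lemma \ref{split}(ii), applied to $\g[\alpha]$, it is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $L=L(\lambda)$. For $r=1$ and a negative root, the theorem follows from Proposition \ref{rank1} and Lemma \ref{split}(i). The module for the opposite root is the dual of this one, so it is isomorphic to it. As the functors commute with direct sums, $\DS_{x_1}\cdots\DS_{x_r}L$ is a direct sum of normalized simple modules for every $r$.

Let $K\subset L$ be the subspace on which all $h_{\beta_i}$ vanish. Since $h_{\beta_i}\in[x,\g]$, the complex $(K,x)$ computes $\DS_xL$. The $\beta_i$ are linearly independent modulo the roots of $\g_x$. So there are rational linear functions $d$ and $w$ on the root lattice which vanish on the roots of $\g_x$ and satisfy
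\[
d(\beta_i)=1,\qquad w(\beta_i)=\hgt\beta_i-\hgt\beta_r .
\]
We use $d$ as the cohomological degree and filter $K$ by the subcomplexes $w\geq p$. These are $\g_x$-submodules, and the filtration is exhaustive. For a fixed degree and a fixed weight of $\g_x$, the functions $w$ and $\hgt$ differ by a constant. As the heights in $L$ are bounded above, the filtration is zero there for $p\gg0$. So the spectral sequence converges.

We claim that its only non-zero differentials are those induced by $x_r,\dots,x_1$, which raise $w$ by $w(\beta_r)<\dots<w(\beta_1)$. By induction on $r$ the analogous claim holds for $x_2+\dots+x_r$, since its filtration is also the filtration by height, up to reindexing. The two spectral sequences agree until the differential which raises $w$ by $w(\beta_1)$, and there they differ by the map induced by $x_1$. The next page is thus $\DS_{x_1}\cdots\DS_{x_r}L$. All later differentials are odd $\g_x$-linear maps of a direct sum of normalized simple modules, so they vanish. This proves the claim.

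It follows that $\DS_xL$ has a separated exhaustive filtration with associated graded module $\DS_{x_1}\cdots\DS_{x_r}L$. The positive root vectors of $\g_x$ generate a locally nilpotent action, so every finitely generated submodule belongs to $\cO$. It has finite length and its composition factors are normalized. By the long exact sequences it is even, and by Lemma \ref{split}(i) it is completely reducible. Hence $\DS_xL$ is completely reducible. It is isomorphic to its associated graded module, because the filtration terminates in each degree and weight. The last assertion of the theorem follows from Lemma \ref{orbits}.
\end{proof}

We end with two consequences. For $M\in\cO$, let $\sch M$ be the character of the even part minus that of the odd part. Let $\Omega=\prod(1-e^{-\gamma})$, where $\gamma$ runs over the even positive roots. Then $\Omega\sch M$ is a finite sum of exponentials. For finite dimensional modules the identity below is due to Hoyt and Reif \cite{HR}; the point here is that it determines the module.

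\begin{corollary}
\label{mult}
Let $\alpha$ be an isotropic root and $0\neq x\in\g_{\pm\alpha}$. Then $\DS_xL(\lambda)\cong\bigoplus_\kappa L_{\g[\alpha]}(\kappa)^{\oplus m_\kappa}$, where the finite multiplicities $m_\kappa$ are determined by
\[
\Omega|_{\ker\alpha}\sum_\kappa m_\kappa\sch L_{\g[\alpha]}(\kappa)=\big(\Omega\sch L(\lambda)\big)\big|_{\ker\alpha}
\]
and the requirement that the direct sum be bounded. In particular, $\DS_xL(\lambda)=0$ if and only if the right-hand side vanishes.
\end{corollary}
\begin{proof}
Take $\alpha$ positive. We show $\Omega|_{\ker\alpha}\sch H(D_\alpha M)=(\Omega\sch M)|_{\ker\alpha}$ by the induction used in Proposition \ref{rank1}. For simple $\alpha$ this is the Euler characteristic of finite dimensional complexes. Odd reflections change nothing. Passing from $M$ to $\Pi TM$ applies $s$ to the fraction $(\Omega\sch M)/\Omega$, because $\Omega\sch M_F=0$. So Lemma \ref{twist}(ii) completes the induction.

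Now compare the terms on which $h_\alpha$ takes its largest value. On the left, $\Omega|_{\ker\alpha}$ contributes a signed monomial times the analogous product for $\g[\alpha]$, which is invertible on bounded series. So the identity determines $\sch\DS_xL(\lambda)$. By Theorem \ref{main} and triangularity, this determines the $m_\kappa$.
\end{proof}

For $\mathfrak{gl}(m|n)$ all irreducible characters in $\cO$ are known \cite{BLW,CLW,CMW}, and for $\mathfrak{osp}(2m+1|2n)$ those of integer and half-integer highest weight are given in \cite{BW}. In these cases Corollary \ref{mult} and Theorem \ref{main} express $\DS_xL$, for every $x$, through the known Kazhdan--Lusztig polynomials. Finally, we return to the infinite tails of Kostant cohomology.

\begin{corollary}
Let $\alpha$ be a simple isotropic root and $0\ne x\in\g_{-\alpha}$. If $\mu\perp\alpha$ and $\lambda-\mu$ is in the root lattice, then
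\[
H_\bullet(\on,L(\lambda))_{\mu-j\alpha}\cong H_\bullet(\on[\alpha],\DS_xL(\lambda))_{\mu|}\qquad\text{for }j\gg0 .
\]
\end{corollary}
\begin{proof}
Combine Lemma \ref{tail}, Proposition \ref{rank1}(ii) and Lemma \ref{split}(i).
\end{proof}

\section*{Appendix: Cohomology on the permutohedral variety}

We keep the notation and the rationality assumption of Section \ref{Kostant}. Let $\mu<\lambda$ be resonant. Up to a shift, $\cF_{\lambda\mu}$ is then the pull-back of an intersection complex $\cG_{\lambda\mu}$ on $\overline\T=\T/\C^\ast$. For sheaves on $\overline\T$ we define classes with $N-1$ in place of $N$. The Gysin sequence of the trivial bundle $\T\to\overline\T$ gives
\begin{equation}
\label{gysin}
E_{\lambda\mu}=z\,[H_c^\bullet(\overline\T,\cG_{\lambda\mu})],\qquad\dim H_c^\bullet(\T,\cF_{\lambda\mu})^\chi=2\dim H_c^\bullet(\overline\T,\cG_{\lambda\mu})^\chi .
\end{equation}

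Let $X$ be the permutohedral compactification of $\overline\T$. It has a divisor for each non-empty proper subset $I'\subset I$, on which the $t_i$ with $i\in I'$ vanish relative to the others. Its orbits correspond to chains $\emptyset=I_0\subsetneq I_1\subsetneq\dots\subsetneq I_k=I$. Put $\kappa_l=\lambda-\sum_{i\in I_l}\alpha_i$. By \eqref{factor}, near such an orbit $\cG_{\lambda\mu}$ is the external product of a perverse sheaf on the orbit with a shifted local system of rank one on the normal torus $(\C^\ast)^{k-1}$. As $\hbar$ is small, this local system is trivial precisely if all $\kappa_l$ are resonant with $\lambda$. In that case the first factor is the external product of the $\cG_{\kappa_{l-1}\kappa_l}$.

Let $X_-$ be the open union of the orbits with $(\nu,\lambda-\kappa_l)<0$ for $0<l<k$, and let $j:\overline\T\to X_-$ be the inclusion. All direct images are derived.

\begin{proposition}
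\label{toric}
The space $V=H_c^\bullet(X_-,j_\ast\cG_{\lambda\mu})^\chi$ satisfies
\[
W_{\lambda\mu}=z[V],\qquad 2\dim V=\dim H_c^\bullet(\T,\cF_{\lambda'\mu'})^\chi ,
\]
with $\lambda',\mu'$ as in \eqref{generic}.
\end{proposition}
\begin{proof}
We stratify $X_-$ by orbits. The normal torus contributes $(-z)^{k-1}$ in the resonant case and zero otherwise. The chains with given weights $\kappa_l$ form one $\Sigma$-orbit. So \eqref{gysin} yields
\[
z[V]=\sum(-1)^{k-1}E_{\kappa_0\kappa_1}\cdots E_{\kappa_{k-1}\kappa_k}.
\]
The sum is over $\lambda=\kappa_0>\dots>\kappa_k=\mu$ with $\sigma(\lambda-\kappa_l)<\sigma$ for $0<l<k$, where $\sigma=\sigma(\lambda-\mu)$.

Let $Y$ be the unitriangular matrix whose entries are the sums of $(-1)^kE_{\kappa_0\kappa_1}\cdots E_{\kappa_{k-1}\kappa_k}$ over chains with $\sigma(\kappa_0-\kappa_l)<\sigma$ for $0<l\leq k$. Then $z[V]=(YE)_{\lambda\mu}$. The off-diagonal entries of $Y$ have slope $<\sigma$, and by cancellation those of $YE$ have slope $\geq\sigma$. Uniqueness of the factorization gives $YE=\prod_{\sigma'\geq\sigma}W^{\sigma'}$. The entry of this product at $(\lambda,\mu)$ is $W_{\lambda\mu}$.

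For the second identity consider the $\Sigma$-invariant function $\varphi=\prod_it_i^{(\nu,\alpha_i)}$ on $\overline\T$, and the inclusion $i:\C^\ast\to\C^\ast\cup\{\infty\}$. We claim that
\begin{equation}
\label{fibre}
V=H_c^\bullet\big(\C^\ast\cup\{\infty\},\,i_\ast(\varphi_!\cG_{\lambda\mu})^\chi\big).
\end{equation}
Subdivide the fan of $X$ by the equation $\nu=0$, and let $X'$ be the toric variety of the cones on which $\nu\leq0$. Then $\varphi$ extends to a proper map $X'\to\C^\ast\cup\{\infty\}$, and $X_-$ is open in $X'$. Let $X_0$ be the preimage of $\C^\ast$, with inclusions $a:\overline\T\to X_0$ and $b:X_0\to X'$. By properness the right-hand side of \eqref{fibre} is $H_c^\bullet(X',b_\ast a_!\cG_{\lambda\mu})^\chi$. The restriction of this complex to $X_-$ is $j_\ast\cG_{\lambda\mu}$, so we must show that its other stalks vanish.

An orbit outside $X_-$ belongs to a cone which meets $\nu=0$ in a non-zero face $\tau$. By the local product structure we may replace $\cG_{\lambda\mu}$ by a local system $\mathcal K$ of rank one on a torus, and assume that the orbit is a point. By contraction to that point, the stalk is $H^\bullet(U_\tau,a_!\mathcal K)$, where $U_\tau$ is the affine toric variety of $\tau$. A cocharacter in the interior of $\tau$ contracts $U_\tau$ to its closed orbit, on which $a_!\mathcal K$ is zero. So the stalk vanishes, and \eqref{fibre} follows.

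The functor $H_c^\bullet(\C^\ast\cup\{\infty\},i_\ast-)$ is Deligne's fibre functor, see \cite{Ka}. On a perverse sheaf it is concentrated in degree zero, by Artin vanishing on the two affine lines in $\mathbb P^1$. Its dimension is the Euler characteristic, which does not change on tensoring with a local system of rank one. Applying this to each perverse cohomology sheaf shows that the total dimension of its value on any complex is invariant under such a twist.

Passing from $(\lambda,\mu)$ to $(\lambda',\mu')$ multiplies $\Phi_{\lambda\mu}$ by $\varphi^{-\hbar c}$. By the projection formula and \eqref{fibre}, this does not change $\dim V$. For $(\lambda',\mu')$ no boundary divisor of $X_-$ is resonant, so the space $V$ of that pair is $H_c^\bullet(\overline\T,\cG_{\lambda'\mu'})^\chi$. Equation \eqref{gysin} concludes the proof.
\end{proof}

\end{document}
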